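\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage[dvipsnames]{xcolor}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=blue, citecolor=ForestGreen, urlcolor=blue!60!black}

\title{A Near-Optimal Space Bound for Every Linear Workload\\ in Turnstile Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{restatedmaintheorem}{Theorem~\ref{thm:main}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Ent}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
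\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\mass}{mass}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a matrix with entries in $[-1,1]$. We consider estimating a coordinate of $Mx$ with root-mean-square error $\eps\|x\|_1$, after one pass over $m$ insertions and deletions to $x$. For every $M$ and every $\eps$, we prove that the optimal memory is between $\Omega(\kappa_\eps(M))$ and $O(\kappa_\eps(M)\log m)$ words, where
\[
\kappa_\eps(M):=1+\min_{M=R+F+E}\left\{\rank R+\frac{\gamma_2(F)}{\eps}+\frac{\|E\|_{\max}^2}{\eps^2}\right\}
\]
and $\gamma_2$ is the Hilbert-space factorization norm. The lower bound holds for arbitrary randomized algorithms on strict turnstile streams of polynomial length. Thus matrix factorization, combined with sampling, is nearly optimal for every workload. One consequence is that counting points in halfplanes needs $\Omega(\eps^{-2})$ words with deletions, although $\widetilde O(\eps^{-4/3})$ words suffice without them. We also find a near-optimal decomposition in polynomial time, through a $(1+\eta)$-approximation algorithm for entrywise $\ell_\infty$ low-rank approximation with polylogarithmic overhead in the rank.

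The proof extracts a factorization from the memory state of an algorithm. It leaves some binary digits of a random input undeleted, chosen so that further digits are hard to predict. The prediction errors for those digits become the columns of the right factor, and the algorithm's own errors supply the rows of the left factor.
\end{abstract}

\section{Introduction}

Fix a matrix $M\in[-1,1]^{q\times n}$. A vector $x\in\Z^n$, initially zero, receives a stream of updates $x_j\leftarrow x_j\pm1$. After one pass we are given a row index $i$, and we must estimate $(Mx)_i$ to within $\eps\|x\|_1$. Bulanek, Kumar, Meka, Nelson and Sarl\'os~\cite{BKMNS} call this the \emph{$M$-point query problem}. We determine its space complexity, up to logarithmic factors, for every $M$ and every $\eps$.

Two factorization norms are relevant:
\[
\gamma_{2,1}(M)=\inf_{M=AB}\|A\|_{2\to\infty}\|B\|_{1\to1},
\qquad
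\gamma_2(M)=\inf_{M=AB}\|A\|_{2\to\infty}\|B\|_{1\to2}.
\]
Both charge $A$ for its longest row in $\ell_2$. The first charges $B$ for its longest column in $\ell_1$ and the second for its longest column in $\ell_2$, so $\gamma_2\le\gamma_{2,1}$. We write $\|E\|_{\max}$ for the largest absolute value of an entry of $E$, and $\log$ for the base-$2$ logarithm.

\paragraph{Motivation.}
Point queries, ranks, range counts, marginals and kernel density estimates are all coordinates of $Mx$ for a suitable $M$. Bulanek et al.\ turn a factorization of $M$ into a sketch, and the main term in their space bound is $\gamma_{2,1}(M)/\eps$ for the best factorization. For the prefix-sum matrix $Q$, Lin, Mirrokni and Woodruff~\cite{LMW} and Bulanek et al.\ showed that $\gamma_{2,1}(Q)$ is $\log^{3/2}n$ up to powers of $\log\log n$. Bhowmik and Hasan~\cite{BH} found the exact order. Bounds of this kind limit one method on one matrix. They leave open how much other algorithms could gain, and whether $\gamma_{2,1}$ is the right parameter for other matrices.

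\paragraph{Turnstile streaming.}
Throughout, $0<\eps\le1$, streams have at most $m$ updates, and
\begin{equation}\label{eq:m}
m\ge\max\{(4n)^4,\,1/\eps\}.
\end{equation}
A word has $\log m$ bits, so an algorithm with $W\in\{1,2,\dots\}$ words has at most $m^W$ memory states. We charge only for writable memory. The algorithm may read a random string and any fixed data that depend on $M$. The stream is fixed before the random string is drawn. It is \emph{strict} if $x\ge0$ at all times.

Let $W_\eps(M)$ be the least number of words for which the answers $\hat y_i$ can satisfy
\[
\E\bigl(\hat y_i-(Mx)_i\bigr)^2\le\eps^2\|x\|_1^2\qquad\text{for every stream and every }i.
\]
Define $W^{\rm pr}_\eps(M)$ in the same way, with the requirement $\Pr[\,|\hat y_i-(Mx)_i|\le\eps\|x\|_1]\ge2/3$.

\paragraph{Differential privacy.}
Factorizations are also used to release $Mx$ privately, and there the comparison with arbitrary algorithms is understood. For every workload, the optimal error under approximate differential privacy is governed by $\gamma_2(M)$, up to polylogarithmic factors~\cite{NTZ,ENU}. For $Q$, recent work gives tight lower bounds against all mechanisms, including purely private ones~\cite{BDL,HL}. We know of no comparable result for general workloads in turnstile streams.

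\paragraph{Three upper bounds.}
If $M$ has rank $r$, then $r$ counters determine $Mx$. If $M$ has a cheap factorization, the method of~\cite{BKMNS} applies. If $\|M\|_{\max}\le\delta$, it suffices to sample $O(\delta^2/\eps^2)$ coordinates with probabilities proportional to $|x_j|$. By linearity, we can split $M$ into three summands and treat each in its own way. This paper answers the following question.
\begin{center}
\emph{Is there any workload on which some algorithm does substantially better?}
\end{center}
To answer no, we must recover an entrywise decomposition of $M$ from an algorithm that need not be linear and that may decode each input in a different way.

\subsection{Our Results}

Define
\begin{equation}\label{eq:kappa}
\kappa_\eps(M):=1+\min_{M=R+F+E}\left\{\rank R+\frac{\gamma_2(F)}{\eps}+\frac{\|E\|_{\max}^2}{\eps^2}\right\},
\end{equation}
where $R,F,E$ range over real $q\times n$ matrices.

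\begin{theorem}[Main theorem]\label{thm:main}
There are absolute constants $c,C>0$ such that, for all $M\in[-1,1]^{q\times n}$, all $0<\eps\le1$, and all $m$ satisfying~\eqref{eq:m},
\[
c\,\kappa_\eps(M)\le W_\eps(M)\le C\,\kappa_\eps(M)\log m,
\qquad
\frac{c\,\kappa_\eps(M)}{\log(2/\eps)}\le W^{\rm pr}_\eps(M)\le C\,\kappa_\eps(M)\log m.
\]
The lower bounds hold for strict streams in which all insertions precede all deletions. The upper bounds are attained by linear sketches on general streams.
\end{theorem}

The gap of $\log m$ cannot be closed with the parameter $\kappa_\eps$, because both bounds on $W_\eps$ are attained (Remark~\ref{rem:tight}). In particular, the theorem does not identify the exact power of $\log n$ for a matrix such as $Q$.

Let $d_k(M)=\min_{\rank R\le k}\|M-R\|_{\max}$. Lemma~\ref{lem:two} shows that $\kappa_\eps(M)$ equals $1+\min_k\{k+d_k(M)^2/\eps^2\}$ up to a factor $O(\sqrt{\log(2qn)})$. So, up to logarithms, the best relative error with $k$ words is $d_k(M)/\sqrt k$. The rank constraint is not convex, but a near-optimal sketch can still be designed efficiently.

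\begin{theorem}[Polynomial-time decomposition]\label{thm:poly}
There is a randomized algorithm that takes a rational $q\times n$ matrix $M$, an integer $k\ge1$, and rationals $\delta>0$ and $0<\eta<1$ with $d_k(M)\le\delta$. It runs in time polynomial in the input length and $1/\eta$. With probability at least $2/3$, it returns $\widehat M$ with
\[
\rank\widehat M=O\bigl(\eta^{-2}k\log^2(2qn)\bigr),\qquad \|M-\widehat M\|_{\max}\le(1+\eta)\delta.
\]
Consequently, a decomposition of cost $O(\kappa_\eps(M)\log^{5/2}(2qn))$ in~\eqref{eq:kappa} can be found in randomized polynomial time.
\end{theorem}

Theorem~\ref{thm:main} reduces streaming lower bounds to estimates on matrices. As an example, we show that deletions have a polynomial cost for a planar analogue of rank queries.

\begin{corollary}[Halfplanes]\label{cor:half}
There is an absolute constant $C$ such that, if $\Delta\ge(2/\eps)^C$ and $M$ is the incidence matrix of halfplanes and points of $[\Delta]^2$, then $\kappa_\eps(M)=\Theta(\eps^{-2})$. Hence $W_\eps(M)=\Omega(\eps^{-2})$ and $W_\eps^{\rm pr}(M)=\Omega(\eps^{-2}/\log(2/\eps))$.
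\end{corollary}

Without deletions, $\eps^{-4/3}$ words suffice up to logarithmic factors, even for mergeable summaries~\cite{STZ,ACHPWY}. With deletions, the corollary shows that random sampling~\cite{FIS} is nearly optimal.

Finally, we identify the norm that governs space bounds proportional to $1/\eps$.

\begin{corollary}[The coefficient of $1/\eps$]\label{cor:gamma}
Let $\|M\|_{\max}=1$ and $K=\sup_{1/n\le\eps\le1}\eps\,W_\eps(M)$. Then
\[
\frac{c\,\gamma_2(M)}{\log^{3/2}(2qn)}\le K\le C\bigl(\gamma_2(M)\sqrt{\log m}+\log m\bigr).
\]
\end{corollary}

Together with~\cite{NTZ,ENU}, this shows that one norm controls both turnstile space and approximately private error, up to polylogarithmic factors, with no restriction on the algorithms in either setting.

\subsection{Comparison with Prior Work}

\paragraph{Comparison with factorization-based sketches.}
The closest works are~\cite{BKMNS,LMW,BH}, whose lower bounds concern the prefix matrix. Ours applies to every matrix and every algorithm. On the algorithmic side, Theorem~\ref{thm:upper} replaces $\gamma_{2,1}(M)$ by $\gamma_2(M)\sqrt{\log m}$. Since $\gamma_2(Q)=O(\log n)$, it recovers the $O(\eps^{-1}\log^{3/2}n)$ words of~\cite{BKMNS} for rank queries on streams of polynomial length. A positive semidefinite kernel with diagonal at most $1$ has $\gamma_2\le1$, so its density estimate can be maintained under deletions in $O(\eps^{-1}\sqrt{\log m}+\log m)$ words. Our estimator is an instance of the classical method of control variates; see~\cite{Novak} for its use in randomized quadrature. It is built from known sketches~\cite{AMS,JW,KNW}.

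\paragraph{Comparison with general sketching lower bounds.}
Li, Nguy\~en and Woodruff~\cite{LNW} convert turnstile algorithms into linear sketches, provided that they are correct on extremely long streams. Kallaugher and Price~\cite{KP} show that this can fail for short streams, and a recent preprint~\cite{Still} revisits the conversion for streams of polynomial length. Such conversions leave the size of the best sketch undetermined, and we do not use them. Andoni, Krauthgamer and Razenshteyn~\cite{AKR} obtain a geometric converse for a different problem, the sketching of norms.

Inserting items at geometrically increasing weights is standard in lower bounds based on augmented indexing~\cite{DIPW,JST}. Lemma~\ref{lem:helly} is a form of the dimension-free Helly theorem~\cite{ABMT}. The new steps are the choice of the undeleted digits and the extraction of a factorization from them.

\paragraph{Comparison with entrywise low-rank approximation.}
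Chierichetti et al.~\cite{CGKLPW} approximate $d_k(M)$ within a factor $O(k)$ using $O(k\log n)$ columns of $M$. Woodruff and Yasuda~\cite{WY} improve the factor to about $\sqrt k$, again with polylogarithmic overhead in the rank. That is the best earlier polynomial-time ratio we know for such an overhead. We borrow the sampling rounds of~\cite{CGKLPW} and the use of $\ell_2$-bounded spanning coefficients from~\cite{WY}. Our addition is that the extra error caused by column selection has small $\gamma_2$ norm. It can therefore be found by a semidefinite program and then compressed by a random projection, as in~\cite{LS}.

\section{Proof of the Main Theorem}

Sections~\ref{sec:reduction}--\ref{sec:global} turn an algorithm with $W$ words into a decomposition of cost $O(W)$. Section~\ref{sec:upper} gives the converse. For real random variables we write $\langle Y,Z\rangle=\E[YZ]$ and $\|Y\|=(\E Y^2)^{1/2}$. We write $a_i\in\R^n$ for the $i$-th row of $M$.

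\subsection{Reduction to a One-Way Summary}\label{sec:reduction}

We insert a random vector and then delete some of its binary digits. The rest of the lower bound uses only the memory state between these two phases.

\begin{definition}[Random Digits]
Let $h=\lfloor\log(m/(2n))\rfloor$ and $\I=[n]\times\{0,\dots,h-1\}$. Let $X=(X_{j,b})_{(j,b)\in\I}$ be independent uniform bits, and put $\xi_{j,b}=2X_{j,b}-1$. For $U\subseteq\I$, define
\[
x^U=\sum_{(j,b)\in U}2^bX_{j,b}\,e_j,\qquad \mass(U)=\sum_{(j,b)\in U}2^b.
\]
\end{definition}

\begin{definition}[Summary]
A \emph{$(W,\eps)$-summary} consists of a random variable $\rho$ independent of $X$ and a function $\Pi$ of $(\rho,X)$ taking at most $m^W$ values, with the following property. Let $\F_U$ be the $\sigma$-field generated by $\rho$, $\Pi$ and the digits $X_{\I\setminus U}$. Then, for every row $i$ and every $U\subseteq\I$,
\begin{equation}\label{eq:summary}
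\bigl\|a_i\cdot x^U-\E[a_i\cdot x^U\mid\F_U]\bigr\|\le\eps\,\mass(U).
\end{equation}
\end{definition}

Note that $U\subseteq U'$ implies $\F_{U'}\subseteq\F_U$.

\begin{lemma}[Algorithms Give Summaries]\label{lem:reduction}
There is a $(W_\eps(M),\eps)$-summary. There is also a $(W,3\eps)$-summary with $W=O(W_\eps^{\rm pr}(M)\log(2/\eps))$.
\end{lemma}

\begin{proof}
Let $\rho$ be the random string, and let $\Pi$ be the memory state after inserting $x^{\I}$. Continue by deleting $x^{\I\setminus U}$. This is a strict stream of length at most $2n2^h\le m$, and its final vector $x^U$ has $\ell_1$ norm at most $\mass(U)$. The deletions depend only on $X_{\I\setminus U}$, so the answer $\hat y_i$ is $\F_U$-measurable. The conditional expectation is the best $\F_U$-measurable estimate in mean square. This proves the first claim.

For the second, run $O(\log(2/\eps))$ independent copies, so that the median answer fails with probability at most $\eps^2$. Clip the median to $[-\mass(U),\mass(U)]$, an interval that contains $a_i\cdot x^U$. The mean squared error is then at most $(\eps^2+4\eps^2)\mass(U)^2$.
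\end{proof}

Until the end of Section~\ref{sec:global}, fix a $(W,\eps)$-summary and set $k=2W$.

\subsection{Entropy and the Choice of a Profile}

We look for a set of undeleted digits such that enlarging it adds little information about $\Pi$. Measure entropy in nats, and define
\[
\Ent(U)=H(\Pi\mid\rho,X_{\I\setminus U}).
\]
This function is nondecreasing in $U$, and $0\le\Ent(U)\le W\ln m=k\ln\sqrt m$.

\begin{lemma}[Entropy Bounds Predictability]\label{lem:info}
If $U\subseteq U'$, then
\[
\sum_{(j,b)\in U'\setminus U}\bigl\|\E[\xi_{j,b}\mid\F_{U'}]\bigr\|^2\le2\bigl(\Ent(U')-\Ent(U)\bigr).
\]
\end{lemma}

\begin{proof}
The digits in $U'\setminus U$ are independent given $(\rho,X_{\I\setminus U'})$. Hence
\[
\Ent(U')-\Ent(U)=I(\Pi;X_{U'\setminus U}\mid\rho,X_{\I\setminus U'})
\ge\sum_{(j,b)\in U'\setminus U}I(\Pi;\xi_{j,b}\mid\rho,X_{\I\setminus U'}).
\]
Each summand is the expected relative entropy of the law of $\xi_{j,b}$ given $\F_{U'}$ with respect to a uniform sign. By Pinsker's inequality, a sign with mean $\beta$ has relative entropy at least $\beta^2/2$.
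\end{proof}

\begin{definition}[Extremal Profile]
For a \emph{profile} $\lambda\in\{0,\dots,h\}^n$, let
\[
U_\lambda=\{(j,b)\in\I:b<\lambda_j\},\qquad w(\lambda)=\sum_{j=1}^n2^{\lambda_j}=n+\mass(U_\lambda).
\]
From now on, $\lambda$ is a profile maximizing $\Ent(U_\lambda)-k\ln w(\lambda)$, and $w=w(\lambda)$.
\end{definition}

\begin{lemma}[Properties of the Extremal Profile]\label{lem:profile}
We have $n\le w\le2^{h-1}$. Moreover, every profile $\lambda'$ satisfies
\begin{equation}\label{eq:extremal}
\Ent(U_{\lambda'})-\Ent(U_\lambda)\le k\ln\frac{w(\lambda')}{w}.
\end{equation}
\end{lemma}

\begin{proof}
Inequality~\eqref{eq:extremal} restates maximality. For $\lambda'=0$ it gives $k\ln(w/n)\le\Ent(U_\lambda)\le k\ln\sqrt m$, so $w\le n\sqrt m$. By~\eqref{eq:m}, $n\sqrt m\le m/(16n)\le2^{h-1}$.
\end{proof}

We use~\eqref{eq:extremal} twice. Raising every entry of $\lambda$ by one produces the low-rank part of $M$. Raising a single entry produces the right factor of the remainder.

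\subsection{The Low-Rank Part}

We first show that the random variables $a_i\cdot x^{U_\lambda}$ all lie close to one subspace of dimension $O(k)$.

\begin{lemma}[Low-Dimensional Background]\label{lem:background}
For every row $i$, we can write
\[
a_i\cdot x^{U_\lambda}=\E[a_i\cdot x^{U_\lambda}]+Y_i+Z_i,\qquad\|Z_i\|\le4\eps w,
\]
where the random variables $Y_1,\dots,Y_q$ span a space of dimension at most $8k$.
\end{lemma}

\begin{proof}
Let $\lambda'=\lambda+(1,\dots,1)$. This is a profile because $2^{\lambda_j}\le w\le2^{h-1}$, and $w(\lambda')=2w$. Put $U'=U_{\lambda'}$ and $D=\operatorname{diag}(2^{\lambda_j})$. Define random vectors $\zeta,\theta\in\R^n$ by
\[
\zeta_j=\xi_{j,\lambda_j},\qquad\theta_j=2^{-\lambda_j}\bigl(x_j^{U_\lambda}-\E x_j^{U_\lambda}\bigr).
\]
The coordinate $x_j^{U_\lambda}$ is uniform on $\{0,\dots,2^{\lambda_j}-1\}$. So the $\theta_j$ are independent and centered, with variance at most $1/12$, and
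\begin{equation}\label{eq:theta}
\|v\cdot\theta\|\le\|v\|_2/\sqrt{12}\qquad\text{for all }v\in\R^n.
\end{equation}
Let $P$ be the orthogonal projection $Y\mapsto Y-\E[Y\mid\F_{U'}]$, and consider the positive semidefinite quadratic form
\[
\mathcal Q(v)=\bigl\|P\bigl(v\cdot(\zeta/2+\theta)\bigr)\bigr\|^2.
\]
The random variables $a_i\cdot x^{U'}$ and $(Da_i)\cdot(\zeta/2+\theta)$ differ by a constant. Thus~\eqref{eq:summary} gives
\begin{equation}\label{eq:Qsmall}
\mathcal Q(Da_i)\le(2\eps w)^2.
\end{equation}

Next we show that $\mathcal Q$ has few small eigenvalues. Let $\beta=\E[\zeta\mid\F_{U'}]$. By Lemma~\ref{lem:info} and~\eqref{eq:extremal}, the matrix $\E[\beta\beta^T]$ has trace at most $2k\ln2\le2k$. Hence $\|v\cdot\beta\|^2\le\|v\|_2^2/4$ on a subspace of codimension at most $8k$. For $v$ in that subspace,
\[
\|P(v\cdot\zeta)\|^2=\|v\|_2^2-\|v\cdot\beta\|^2\ge\tfrac34\|v\|_2^2,
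\]
and the triangle inequality and~\eqref{eq:theta} give
\[
\sqrt{\mathcal Q(v)}\ge\Bigl(\frac{\sqrt3}{4}-\frac1{\sqrt{12}}\Bigr)\|v\|_2=\frac{\|v\|_2}{\sqrt{48}}.
\]
By the Courant--Fischer theorem, the eigenvectors of $\mathcal Q$ with eigenvalue below $1/48$ span a space $V$ of dimension at most $8k$.

Write $Da_i=v_i+v_i'$ with $v_i\in V$ and $v_i'\perp V$. Then $\|v_i'\|_2\le2\sqrt{48}\,\eps w$ by~\eqref{eq:Qsmall}. Set $Y_i=v_i\cdot\theta$ and $Z_i=v_i'\cdot\theta$. Their sum is $a_i\cdot x^{U_\lambda}-\E[a_i\cdot x^{U_\lambda}]$, and~\eqref{eq:theta} gives $\|Z_i\|\le4\eps w$.
\end{proof}

\subsection{Prediction Errors and Local Factorizations}

In this subsection assume $n\ge8k$. Since $w\ge n$, there is an integer $\ell\ge0$ with
\begin{equation}\label{eq:ell}
2^{\ell+1}\le\frac{w}{4k}<2^{\ell+2}.
\end{equation}
Lemma~\ref{lem:profile} shows that $\ell+1\le h$.

\begin{definition}[Light and Heavy Columns]
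A column $j$ is \emph{light} if $\lambda_j\le\ell$, and \emph{heavy} otherwise. For a set $T$ of light columns, let $U(T)=U_\lambda\cup(T\times\{\ell\})$. This union is disjoint.
\end{definition}

A heavy column contributes at least $2^{\ell+1}>w/(8k)$ to $w$, so there are fewer than $8k$ heavy columns.

\begin{lemma}[Column Vectors]\label{lem:phi}
For each light column $j$, there is a random variable $\phi_j$ such that
\[
\|\phi_j\|\le\sqrt2,\qquad\langle\phi_j,\xi_{j,\ell}\rangle=1,
\]
and $\phi_j$ is orthogonal to every square-integrable $\F_{U(\{j\})}$-measurable random variable.
\end{lemma}

\begin{proof}
Obtain $\lambda'$ from $\lambda$ by raising its $j$-th entry to $\ell+1$. Then $U(\{j\})\subseteq U_{\lambda'}$. Monotonicity of $\Ent$, together with~\eqref{eq:extremal} and~\eqref{eq:ell}, gives
\[
\Ent(U(\{j\}))-\Ent(U_\lambda)\le k\ln\bigl(1+2^{\ell+1}/w\bigr)\le\tfrac14.
\]
Let $\psi_j=\xi_{j,\ell}-\E[\xi_{j,\ell}\mid\F_{U(\{j\})}]$. By Lemma~\ref{lem:info}, the conditional expectation has squared norm at most $1/2$. Hence $\langle\psi_j,\xi_{j,\ell}\rangle=\|\psi_j\|^2\ge1/2$. Take $\phi_j=\psi_j/\|\psi_j\|^2$.
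\end{proof}

Each $\phi_j$ depends only on its column. The next theorem shows that these same vectors serve as the right factor on every small set of columns.

\begin{theorem}[Local Factorization]\label{thm:local}
There is a matrix $R$ of rank at most $16k$ that agrees with $M$ on the heavy columns and has the following property. For every row $i$ and every set $T$ of at most $k$ light columns, there is a random variable $u_{i,T}$ with
\[
\|u_{i,T}\|\le192\,\eps k,\qquad M_{ij}-R_{ij}=\langle u_{i,T},\phi_j\rangle\quad\text{for all }j\in T.
\]
\end{theorem}

\begin{proof}
Set $R_{ij}=-2^{1-\ell}\langle Y_i,\phi_j\rangle$ for light $j$, and $R_{ij}=M_{ij}$ for heavy $j$. The light columns of $R$ have rank at most $8k$ by Lemma~\ref{lem:background}, so $\rank R\le16k$.

Fix $i$ and $T$, and consider the estimation error
\[
\Psi=a_i\cdot x^{U(T)}-\E[a_i\cdot x^{U(T)}\mid\F_{U(T)}].
\]
Since $\mass(U(T))\le w+k2^\ell\le2w$, we have $\|\Psi\|\le2\eps w$. By Lemma~\ref{lem:background} and the identity $X_{j,\ell}=(1+\xi_{j,\ell})/2$,
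\begin{equation}\label{eq:Psi}
\Psi=Y_i+Z_i+2^{\ell-1}\sum_{j'\in T}M_{ij'}\,\xi_{j',\ell}+f,
\end{equation}
where $f$ is bounded and $\F_{U(T)}$-measurable.

Now let $j\in T$. Then $f$ is $\F_{U(\{j\})}$-measurable, because $U(\{j\})\subseteq U(T)$. So is $\xi_{j',\ell}$ for each $j'\in T\setminus\{j\}$, because $(j',\ell)\notin U(\{j\})$. By Lemma~\ref{lem:phi}, all these terms are orthogonal to $\phi_j$. Pairing~\eqref{eq:Psi} with $\phi_j$ therefore leaves
\[
\langle\Psi,\phi_j\rangle=\langle Y_i,\phi_j\rangle+\langle Z_i,\phi_j\rangle+2^{\ell-1}M_{ij}.
\]
This is the required identity with $u_{i,T}=2^{1-\ell}(\Psi-Z_i)$. Finally, $w<16k2^\ell$ by~\eqref{eq:ell}, so $\|u_{i,T}\|\le2^{1-\ell}\cdot6\eps w\le192\,\eps k$.
\end{proof}

\subsection{Local-to-Global Transfer}\label{sec:global}

It remains to remove the dependence of $u_{i,T}$ on $T$. Doing so creates the entrywise error term in~\eqref{eq:kappa}.

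\begin{lemma}[Dimension-Free Helly Lemma]\label{lem:helly}
Let $(\phi_j)_{j\in J}$ be finitely many vectors of norm at most $\sigma$ in a Hilbert space, and let $(b_j)_{j\in J}$ be real numbers. Suppose that, for every $T\subseteq J$ with $|T|\le k$, the equations $\langle u,\phi_j\rangle=b_j$ for $j\in T$ have a solution of norm at most $\Lambda$. Then some $u$ in the span of the $\phi_j$ satisfies
\[
\|u\|\le\Lambda,\qquad|b_j-\langle u,\phi_j\rangle|\le\sigma\Lambda/\sqrt k\quad\text{for all }j\in J.
\]
\end{lemma}

\begin{proof}
For $|T|\le k$, let $u_T$ be the solution of minimum norm. It lies in the span of $(\phi_j)_{j\in T}$, and $\|u_T\|\le\Lambda$. Start from $T=\emptyset$. If $|T|<k$ and $u_T$ violates the conclusion at some $j$, add $j$ to $T$. The difference $u_{T\cup\{j\}}-u_T$ then has norm greater than $\Lambda/\sqrt k$. It is orthogonal to $\phi_{j'}$ for all $j'\in T$, and hence to $u_T$. So the squared norm of the solution grows by more than $\Lambda^2/k$. This cannot happen $k$ times.
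\end{proof}

\begin{theorem}[Summaries Give Decompositions]\label{thm:lower}
If a $(W,\eps)$-summary exists, then $M=R+F+E$ with
\[
\rank R\le16k,\qquad\gamma_2(F)\le272\,\eps k,\qquad\|E\|_{\max}\le272\,\eps\sqrt k,
\]
where $k=2W$. In particular, $\kappa_\eps(M)=O(W)$.
\end{theorem}

\begin{proof}
If $n<8k$, take $R=M$. Otherwise take $R$ from Theorem~\ref{thm:local}. For each row $i$, apply Lemma~\ref{lem:helly} to the light columns, with $b_j=M_{ij}-R_{ij}$, $\sigma=\sqrt2$ and $\Lambda=192\,\eps k$. Call the resulting vector $u_i$. Let $F_{ij}=\langle u_i,\phi_j\rangle$ on light columns and $F_{ij}=0$ on heavy columns, and let $E=M-R-F$. Both bounds follow from $192\sqrt2\le272$.
\end{proof}

\subsection{A Matching Sketch}\label{sec:upper}

The sketch first forms a sparse estimate $\tilde x$ of $x$ by sampling. It then estimates $M(x-\tilde x)$ from the decomposition. We use two published results.

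\begin{theorem}[$\ell_1$ Sampling and Norm Estimation]\label{thm:known}
Consider streams of at most $m$ unit updates in dimension $n\le m$, with free access to random bits and final vector $x\ne0$. Fix any constant $c\ge1$.
\begin{enumerate}
\item \emph{(Jayaram and Woodruff~\cite{JW}.)} There is a linear sketch of $O(\log^2m)$ bits that reports failure with probability at most $1/2$. Conditioned on not failing, it returns each index $j$ with probability $|x_j|/\|x\|_1\pm m^{-c}$. With probability at least $1-m^{-c}$, it also returns a $(1\pm\frac12)$-approximation to $x_j$, and hence $\sgn x_j$.
\item \emph{(Kane, Nelson and Woodruff~\cite{KNW}, with median amplification.)} For $1\le t\le m$, there is a linear sketch of $O(t\log^2m)$ bits that returns $(1\pm t^{-1/2})\|x\|_1$ with probability at least $1-m^{-c}$.
\end{enumerate}
\end{theorem}

\begin{lemma}[Sampled Estimate]\label{lem:sample}
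For every integer $t\ge1$, there is a linear sketch of $O(t\log m)$ words that returns $\tilde x\in\R^n$ such that, for every fixed matrix $B$ with $n$ columns,
\[
\E\|B(x-\tilde x)\|_2^2\le\frac9t\,\|B\|_{1\to2}^2\,\|x\|_1^2.
\]
\end{lemma}

\begin{proof}
If $t>n$, store $x$. Otherwise keep $4t$ independent samplers, a norm estimate $L$ clipped to $[0,m]$, and the inner product of $x$ with a uniform vector in $[m^c]^n$. Return $\tilde x=0$ if that inner product vanishes or if fewer than $t$ samplers succeed. In the remaining case, let $(j_s,\sigma_s)_{s\le t}$ be the indices and signs from the first $t$ successes, and return
\[
\tilde x=\frac Lt\sum_{s=1}^t\sigma_se_{j_s}.
\]

This is exact when $x=0$. So assume $\|x\|_1\ge1$, and normalize $\|B\|_{1\to2}=1$. Couple each sampler with an ideal one that fails with the same probability and otherwise returns an exact sample and its sign. If $c$ is a large enough constant, then outside an event of probability $m^{-3}$ all the couplings agree, the inner product is nonzero, and $L$ is accurate. That event contributes at most $(2m)^2m^{-3}\le4\|x\|_1^2/t$ to the expectation. By Chebyshev's inequality, fewer than $t$ samplers succeed with probability at most $1/t$. This contributes at most $\|x\|_1^2/t$.

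Given at least $t$ ideal successes, let $\bar x$ be the estimate formed from the ideal samples, with $\|x\|_1$ in place of $L$. Then $B\bar x$ is an average of $t$ independent vectors, each with mean $Bx$ and norm at most $\|x\|_1$. Hence $\E\|B(x-\bar x)\|_2^2\le\|x\|_1^2/t$. Outside the bad events, $\|B(\bar x-\tilde x)\|_2\le\|x\|_1/\sqrt t$. So this last case contributes at most $4\|x\|_1^2/t$.
\end{proof}

\begin{theorem}[Decompositions Give Sketches]\label{thm:upper}
Let $M=R+F+E$ with $\rank R=r$, $\gamma_2(F)=\gamma$ and $\|E\|_{\max}=\delta$. Then a linear sketch attains
\[
W_\eps(M)=O\left(r+\frac{\gamma\sqrt{\log m}}{\eps}+\Bigl(1+\frac{\delta^2}{\eps^2}\Bigr)\log m\right).
\]
\end{theorem}

\begin{proof}
We may assume that $\gamma/\eps$ and $\delta^2/\eps^2$ are at most $n$, since otherwise we can store $x$. Write $F=AB$ with inner dimension at most $n$, $\|A\|_{2\to\infty}\le\gamma$ and $\|B\|_{1\to2}\le1$. Let $R_0$ consist of $r$ rows of $R$ that span a parallelepiped of maximum volume. By Cramer's rule, every row of $R$ is a combination of these rows with coefficients in $[-1,1]$. Set
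\[
t=1+\left\lceil\frac{72\delta^2}{\eps^2}+\frac{12\gamma}{\eps\sqrt{\log m}}\right\rceil,
\qquad
p=1+\left\lceil\frac{12\gamma\sqrt{\log m}}{\eps}\right\rceil.
\]
Let $S$ be a matrix with $p$ rows and independent uniform entries $\pm1/\sqrt p$. Store $R_0x$, $SBx$, and an independent copy of the sketch from Lemma~\ref{lem:sample}. With $z=x-\tilde x$, the decoder can compute $Rz$ and $SBz$. It answers with the requested coordinate of
\[
\hat y=M\tilde x+Rz+AS^TSBz.
\]
The error is $\hat y-Mx=-Ez+A(S^TS-I)Bz$. For fixed vectors $u$ and $v$, the quantity $u^T(S^TS-I)v$ has mean zero and variance at most $2\|u\|_2^2\|v\|_2^2/p$. Apply Lemma~\ref{lem:sample} to the $i$-th row of $E$ and to $B$. This gives
\[
\E\bigl(\hat y_i-(Mx)_i\bigr)^2\le\frac9t\Bigl(\delta^2+\frac{2\gamma^2}{p}\Bigr)\|x\|_1^2\le\frac{\eps^2}4\|x\|_1^2.
\]

It remains to account for precision. The numbers $r$ and $p$, the entries of $R_0$ and $SB$, and the coefficients with which $R_0x$ and $SBx$ enter $\hat y_i$ all have magnitude at most $m^{O(1)}$. Round the entries of $R_0$ and $SB$ used for updates to multiples of $m^{-C}$, for a large constant $C$. This changes $\hat y_i$ by at most $\|x\|_1/(2m)\le\eps\|x\|_1/2$, and each counter now fits in $O(1)$ words. The total is $O(r+p+t\log m)$ words.
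\end{proof}

\subsection{Final Bounds}

\begin{restatedmaintheorem}[Main theorem]
There are absolute constants $c,C>0$ such that, for all $M\in[-1,1]^{q\times n}$, all $0<\eps\le1$, and all $m$ satisfying~\eqref{eq:m},
\[
c\,\kappa_\eps(M)\le W_\eps(M)\le C\,\kappa_\eps(M)\log m,
\qquad
\frac{c\,\kappa_\eps(M)}{\log(2/\eps)}\le W^{\rm pr}_\eps(M)\le C\,\kappa_\eps(M)\log m.
\]
The lower bounds hold for strict streams in which all insertions precede all deletions. The upper bounds are attained by linear sketches on general streams.
\end{restatedmaintheorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Definition~\eqref{eq:kappa} gives $\kappa_\eps\le s^2\kappa_{s\eps}$ for all $s\ge1$. Both lower bounds now follow from Lemma~\ref{lem:reduction} and Theorem~\ref{thm:lower}, using $s=3$ for the second. Theorem~\ref{thm:upper}, applied to an optimal decomposition, gives the upper bound on $W_\eps$. Finally, $W^{\rm pr}_\eps\le W_{\eps/2}$ by Chebyshev's inequality, and $\kappa_{\eps/2}\le4\kappa_\eps$.
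\end{proof}

\begin{remark}[Both Bounds Are Attained]\label{rem:tight}
A single all-ones row has $W_\eps=1$ and $\kappa_\eps\le2$. For the other extreme, let $M$ be an $n\times n$ Hadamard matrix, $\eps=1/10$ and $m=(4n)^4$. Then $\kappa_\eps(M)\le101$, while the usual indexing argument~\cite{JST} gives $W_\eps(M)=\Omega(\log m)$.

To see this, insert $10^b$ copies of an independent uniform index $J_b$, for $\Omega(\log m)$ consecutive values of $b$. Fix one $b$, and delete the copies inserted at larger values. Orthogonality gives $\E\|M^{-1}\hat y-x\|_2^2\le\eps^2\|x\|_1^2$. By Markov's inequality, the largest coordinate of $M^{-1}\hat y$ is $J_b$ with probability at least $31/32$. Fano's inequality and the chain rule show that the memory has $\Omega(\log n\log m)$ bits.
\end{remark}

\section{Proofs of the Remaining Results}

We use two standard facts about a real $q\times n$ matrix $F$. John's theorem gives~\cite{LMSS}
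\begin{equation}\label{eq:john}
\|F\|_{\max}\le\gamma_2(F)\le\sqrt{\rank F}\,\|F\|_{\max}.
\end{equation}
The Johnson--Lindenstrauss lemma for inner products gives, for every integer $p\ge1$,
\begin{equation}\label{eq:jl}
d_p(F)\le C\gamma_2(F)\sqrt{\log(2qn)/p}.
\end{equation}
Given a factorization of $F$, a random projection finds such an approximation with probability at least $1/2$; see~\cite{LS}. (If $p<\log(2qn)$, the zero matrix suffices.)

\subsection{Approximate Rank and the Coefficient of \texorpdfstring{$1/\eps$}{1/epsilon}}

\begin{lemma}[Two-Term Form]\label{lem:two}
Let $\kappa'_\eps(M)=1+\min_{k\ge0}\{k+d_k(M)^2/\eps^2\}$. Then
\[
\kappa_\eps(M)\le\kappa'_\eps(M)\le C\kappa_\eps(M)\sqrt{\log(2qn)}.
\]
\end{lemma}

\begin{proof}
Taking $F=0$ in~\eqref{eq:kappa} proves the first inequality. For the second, let $M=R+F+E$ be optimal, and put $p=1+\lceil\gamma_2(F)\sqrt{\log(2qn)}/\eps\rceil$. By~\eqref{eq:jl}, $d_p(F)^2/\eps^2=O(p)$. Take $k=\rank R+p$, for which $d_k(M)\le d_p(F)+\|E\|_{\max}$.
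\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gamma}]
The upper bound is Theorem~\ref{thm:upper} with $F=M$. For the lower bound, note that $K\ge1$ and that $\kappa_\eps(M)\le n+1$ for all $\eps$. So Theorem~\ref{thm:main} gives a number $K'$ with $1\le K'=O(K)$ such that $\kappa_\eps(M)\le K'/\eps$ for all $\eps\in(0,1]$.

For an integer $k\ge K'$, take $\eps=K'/k$. We obtain $M=R+F+E$ with $\rank R\le k$, $\gamma_2(F)\le K'$ and $\|E\|_{\max}\le K'/\sqrt k$. By~\eqref{eq:jl},
\[
d_{2k}(M)\le CK\sqrt{\log(2qn)/k}.
\]
The same bound holds for $1\le k<K'$, since $\|M\|_{\max}=1$.

Let $R_0=0$, and for $s\ge1$ let $R_s$ attain $d_{2^s}(M)$. Then $R_s=M$ for $s=\lceil\log(2n)\rceil$. By~\eqref{eq:john}, each difference $R_s-R_{s-1}$ has $\gamma_2$ norm $O(K\sqrt{\log(2qn)})$. The triangle inequality for $\gamma_2$ finishes the proof.
\end{proof}

\subsection{Computing a Decomposition}

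\begin{proof}[Proof of Theorem~\ref{thm:poly}]
For the analysis, fix $M=R+E$ with $\rank R\le k$ and $\|E\|_{\max}\le\delta$. In this proof, subscripts on matrices select columns. The algorithm keeps a set $J$ of columns still to be approximated, initially $[n]$. Once $|J|\le16k$, it copies those columns exactly and stops. Until then it repeats the following round.

\smallskip\noindent\textbf{1. Sample columns.}
Draw a list $T$ of $8k$ independent uniform elements of $J$. Call $j\in J$ \emph{good} if $R_j=R_Tc_j$ for some $c_j$ with $\|c_j\|_2\le1$. We claim that, with probability at least $1/2$, at least half of $J$ is good.

Append an independent uniform $j\in J$ to $T$, in position $*$. Let $P$ be the orthogonal projection of $\R^{8k+1}$ onto the row space of $(R_T,R_j)$. Its trace is at most $k$, so exchangeability gives $\E P_{**}\le1/8$ and $\Pr[P_{**}>1/2]\le1/4$. The identities $(R_T,R_j)P=(R_T,R_j)$ and $P^2=P$ give
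\[
(1-P_{**})R_j=R_TP_{T,*},\qquad\|P_{T,*}\|_2^2=P_{**}(1-P_{**}).
\]
Thus $j$ is good whenever $P_{**}\le1/2$. The claim follows from Markov's inequality.

\smallskip\noindent\textbf{2. Solve a semidefinite program.}
The variables are $z_j\in[0,1]$ and $c_j\in\R^{8k}$ for $j\in J$, and a matrix $F\in\R^{q\times J}$. Maximize $\sum_jz_j$ subject to
\[
\gamma_2(F)\le\delta\sqrt{8k},\qquad\|c_j\|_2\le1,\qquad\|z_jM_j-M_Tc_j-F_j\|_\infty\le\delta z_j\quad(j\in J).
\]
The first constraint says that $F$ is the off-diagonal block of a positive semidefinite matrix with diagonal entries at most $\delta\sqrt{8k}$. So this is a semidefinite program.

Its optimum is at least the number of good columns. Indeed, for good $j$ take $z_j=1$, the vector $c_j$ from Step~1, and $F_j=-E_Tc_j$, so that $M_j-M_Tc_j-F_j=E_j$. Set all other variables to zero. The rows of $E_T$ have Euclidean norm at most $\delta\sqrt{8k}$, which verifies the constraint on $F$.

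All variables are bounded. Hence in polynomial time we can find a solution, with an explicit factorization of $F$, whose value is at least the optimum minus $0.01$ and whose constraints are violated by at most $\eta\delta/8$. If half of $J$ is good, then $\sum_jz_j\ge0.49|J|$. In that case the set $J'=\{j:z_j\ge1/4\}$ has at least $0.3|J|$ elements.

\smallskip\noindent\textbf{3. Compress the correction.}
Use~\eqref{eq:jl} to find $\widehat F$ of rank $O(\eta^{-2}k\log(2qn))$ with $\|F-\widehat F\|_{\max}\le\eta\delta/8$. If this fails, or if $|J'|<0.3|J|$, discard the round. Otherwise set
\[
\widehat M_j=(M_Tc_j+\widehat F_j)/z_j\qquad(j\in J'),
\]
and remove $J'$ from $J$. These columns have error at most $\delta+4(\eta\delta/8+\eta\delta/8)=(1+\eta)\delta$, and they span a space of dimension $O(\eta^{-2}k\log(2qn))$.

\smallskip
Each round succeeds with probability at least $1/4$. So $O(\log(2n))$ rounds suffice with probability at least $2/3$, and we abort if more are needed. This proves the first statement.

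For the second, run the algorithm for every $k\in[n+1]$, with $\delta=\eps\lceil\sqrt k\rceil$ and $\eta=1/2$. Keep the cheapest of the resulting decompositions $M=\widehat M+0+(M-\widehat M)$. The hypothesis $d_k(M)\le\delta$ holds for $k=\lceil\kappa'_\eps(M)\rceil$, and a successful run with this $k$ has cost $O(k\log^2(2qn))$. Now apply Lemma~\ref{lem:two}.
\end{proof}

\subsection{Halfplanes}

We need to know that the halfplane matrix is far from every matrix of small $\gamma_2$ norm. Hatami, Hosseini and Lovett~\cite{HHL} discovered this phenomenon for matrices of sign rank three. We include a short Fourier proof of the version used here.

\begin{lemma}[Halfplanes Have No Cheap Approximate Factorization]\label{lem:margin}
Let $g\ge2$ be an integer and $\Delta\ge4g^6$. Let $M$ be the incidence matrix of halfplanes and points of $[\Delta]^2$. If $\|M-Z\|_{\max}\le1/4$, then $\gamma_2(Z)\ge cg/\sqrt{\ln g}$.
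\end{lemma}

\begin{proof}
Put $L=g^3$ and $\tau=g^4\le L^2$. Restrict to the $4L^3$ points $(u,v)\in[L]\times[4L^2]$, and to the $L^3$ halfplanes $v\ge\alpha u+\beta$ with integers $1\le\alpha\le L$ and $L^2<\beta\le2L^2$. Define a test matrix by
\[
Y_{(\alpha,\beta),(u,v)}=f(v-\alpha u-\beta),\qquad f=\mathbf 1_{[0,\tau)}-\mathbf 1_{[-\tau,0)}.
\]
Each row of $Y$ has $L\tau$ entries equal to $1$, at which $M=1$, and $L\tau$ entries equal to $-1$, at which $M=0$. Hence $\sum_{i,j}Y_{ij}Z_{ij}\ge L^4\tau/2$. The trace norm of the restriction of $Z$ is at most $\sqrt{L^3\cdot4L^3}\,\gamma_2(Z)$. Therefore
\begin{equation}\label{eq:dual}
\gamma_2(Z)\ge\frac{L\tau}{4\|Y\|_{2\to2}}.
\end{equation}

Letting $v$ and $\beta$ range over $\Z$ can only increase $\|Y\|_{2\to2}$. The Fourier transform in these variables then gives
\[
\|Y\|_{2\to2}\le\sup_{0<\omega\le1/2}|\hat f(\omega)|\,\|A_\omega\|_{2\to2},
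\qquad A_\omega=(e^{2\pi\mathrm i\omega\alpha u})_{\alpha,u\in[L]},
\]
where
\[
|\hat f(\omega)|=\frac{2\sin^2(\pi\omega\tau)}{\sin(\pi\omega)}\le\frac{\sin^2(\pi\omega\tau)}{\omega}.
\]
If $\omega\ge1/(2L)$, the product is at most $2L\cdot L$. If $\omega<1/(2L)$, summing a geometric series shows that $|(A_\omega^*A_\omega)_{u,u'}|\le1/(2\omega|u-u'|)$ for $u\ne u'$. The diagonal entries equal $L$, so Schur's test gives $\|A_\omega\|_{2\to2}^2\le(2+\ln L)/\omega$. Since $\sin^4y\le y^3$ for $y\ge0$, the square of the product is at most $\pi^3\tau^3(2+\ln L)$. Because $\tau^3=L^4$, both cases give $\|Y\|_{2\to2}=O(L^2\sqrt{\ln L})$. Substituting into~\eqref{eq:dual} proves the lemma.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:half}]
Taking $E=M$ gives $\kappa_\eps(M)\le1+\eps^{-2}$. Suppose that $\kappa_\eps(M)\le1/(16\eps^2)$, and let $M=R+F+E$ be optimal. Then
\[
\rank R\le\frac1{16\eps^2},\qquad\gamma_2(F)\le\frac1{16\eps},\qquad\|E\|_{\max}\le\frac14.
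\]
In particular $\|R\|_{\max}\le2/\eps$, so~\eqref{eq:john} gives
\[
\gamma_2(R+F)\le\frac1{4\eps}\cdot\frac2\eps+\frac1{16\eps}\le\eps^{-2}.
\]
Take $g=\lceil C'\eps^{-3}\rceil$ with $C'$ a large constant, and choose $C$ so that $(2/\eps)^C\ge4g^6$. Then $Z=R+F$ contradicts Lemma~\ref{lem:margin}. Thus $\kappa_\eps(M)=\Theta(\eps^{-2})$, and Theorem~\ref{thm:main} gives the space bounds.
\end{proof}

\end{document}
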